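\documentclass[12pt,oneside,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand\ve{\varepsilon}
\newcommand\E{\mathbb E}
\newcommand\Q{\mathbb Q}
\newcommand\X{\mathcal X}
\newcommand\T{\mathcal T}
\newcommand\R{\mathcal R}
\newcommand\CC{\mathcal C}
\newcommand\A{\mathcal A}
\newcommand\one{\mathbf 1}
\newcommand\bN{\mathbf N}
\newcommand\bM{\mathbf M}
\newcommand\bn{\mathbf n}
\newcommand\by{\mathbf y}
\newcommand\bl{\boldsymbol\ell}
\newcommand\mm{\mathfrak m}

\begin{document}
\title[The limit of sieve methods for clusters of primes]{On the limit of sieve methods\\ for finding many primes in a bounded interval}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
With level of distribution $\theta$, the Maynard--Tao sieve finds $(\theta/2+o(1))\log k$ primes among $k$ admissible shifts, while the parity phenomenon only rules out finding about $k/2$. We close this gap, which was pointed out by J.~Maynard. We construct a nonnegative weight on tuples of integers which preserves exactly all the averages used by a sieve, and under which no $k$ consecutive entries contain more than $(\theta/2+o(1))\log k$ primes. First we reduce to a question on polynomials in finitely many variables. Then we show that a sieve weight of arbitrary sign in dimension $k$ is controlled by a quadratic form in dimension at most $2k$, whose norm we estimate. The weight is obtained by duality. Thus no sieve argument can lower the exponent in $\liminf(p_{n+m}-p_n)\le e^{(2/\theta+o(1))m}$, even if it is supplied with the distribution of prime $r$-tuples for a fixed $r$.
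\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\subsection{The problem as raised by Maynard}
Write $H_m:=\liminf_{n\to\infty}(p_{n+m}-p_n)$. Refining the method of Goldston, Pintz and Y\i ld\i r\i m \cite{GPY}, Maynard \cite{M1} and Tao proved the following. If the primes have level of distribution $\theta$, then every admissible $k$-tuple has infinitely many translates containing at least $(\theta/2+o(1))\log k$ primes. Consequently
\begin{equation}\label{MT}
H_m\le \exp\big((2/\theta+o(1))m\big).
\end{equation}
The constant in the exponent is $4$ by the Bombieri--Vinogradov theorem, and $2$ on the Elliott--Halberstam conjecture. Distribution estimates slightly beyond $\theta=1/2$ have reduced $4$ to $3.8075$, see \cite{P,BI,St}. The expected order of $H_m$ is only $m\log m$, so one would like to know whether a better sieve could remove the exponential.

Polymath \cite{P} showed that the supremum $M_k$ in Maynard's variational problem is at most $\frac{k}{k-1}\log k$. This is sharp up to a bounded term; see \cite{Le} for recent lower bounds. It concerns, however, one family of weights used in one particular way. For sieve arguments in general the known obstruction is the parity phenomenon, which only forbids finding about $k/2$ primes. In his ICM lecture Maynard \cite[\S6]{M2} draws attention to this. He expects that $\log k$ is close to the limit for weights formed from short divisor sums, and notes that no general barrier beyond parity is known. Here we establish such a barrier, with the best possible constant.

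\subsection{Conditions and the extremal quantity}\label{sec:conditions}
We must first say what a sieve argument is. It treats $n+h_1,\dots,n+h_K$ as $K$ integers of which certain averages are known, and combines these averages by an inequality valid for each tuple separately. Accordingly, let $\X$ be the set of integers in $(x,2x]$, and let $\E_0$ be the average over $\bn=(n_1,\dots,n_K)\in\X^K$. Fix $1/2\le\theta\le1$ and integers $K\ge k$ and $r\ge1$. Let $b(n)$ be the largest divisor of $n$ composed of primes $\le x^{1/k}$. A \emph{test} is a function
\begin{equation}\label{test}
T(\bn)=\Phi\big(b(n_1),\dots,b(n_K)\big)\prod_{i=1}^K f_i(n_i),
\end{equation}
where $\Phi$ is arbitrary, $f_i$ is arbitrary for $i$ in some set $I$, and $f_i(n)=\one_{d_i\mid n}$ for $i\notin I$, subject to one of the conditions
\begin{equation}\label{levels}
\text{(I)}\quad I=\emptyset,\ \ \prod_i d_i\le x,\qquad\qquad
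\text{(II)}\quad |I|\le r,\ \ \prod_{i\notin I}d_i\le x^\theta .
\end{equation}
We call the test \emph{simple} if $\Phi=1$.

Condition (I) grants the count of integers in progressions to all moduli up to $x$. Condition (II) with $r=1$ grants level $\theta$ for the primes and for every other function of a single entry, as in the generalized Elliott--Halberstam conjecture. With $r\ge2$ it also grants the count of prime $r$-tuples in progressions. Taking $K>k$ lets the argument use any number of auxiliary shifts.

The factor $\Phi$ accounts for local conditions. A small prime $p$ divides the numbers $n+h_i$ in a pattern governed by the residues $h_i \bmod p$, and the usual probabilistic model imposes this by multiplying the uniform measure by a nonnegative function of the $b(n_i)$. As $\Phi$ is arbitrary, one construction will serve for all choices of the $h_i$.

Call $\bn$ \emph{$m$-sparse} if any $k$ consecutive entries contain at most $m$ primes. A sieve proof that more than $m$ primes occur is a \emph{certificate}: a linear combination $T$ of tests such that
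\begin{equation}\label{cert}
\E_0T>0,\qquad T(\bn)\le0\ \text{ for all $m$-sparse $\bn$}.
\end{equation}
The coefficients may have any sign and any size. The proof of \eqref{MT} uses $T=(\sum_{i\le k}\one_{n_i\text{ prime}}-m)\Theta^2$ with a divisor sum $\Theta$.

Dually, call $w:\X^K\to[0,\infty)$ an \emph{invisible weight} if $\E_0(wT)=\E_0T$ for every test $T$. By Farkas' lemma a certificate exists if and only if no invisible weight is supported on the $m$-sparse tuples. So the number of primes which can be certified is
\begin{equation}\label{problem}
\mm(k):=\min\{m:\ \text{some invisible weight is supported on $m$-sparse tuples}\}.
\end{equation}
Measuring the power of a sieve by such a duality goes back to Selberg \cite{Se}; see \cite{FM} for a recent treatment of a single sequence. The heuristic parity argument for tuples in \cite[\S8]{P} has the same form, with $w$ built from the Liouville function.

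We shall prove that, for $x$ large in terms of $k$,
\begin{equation}\label{answer}
\mm(k)=\big(\theta/2+o(1)\big)\log k\qquad(k\to\infty),
\end{equation}
uniformly for $K\ge k$ and $r=o(\log k)$. The precise statement is Theorem~\ref{t:main}. Like the parity barrier, it is a statement about a method, and gives no upper bound for clusters of actual primes. It does not apply to arguments using information outside \eqref{levels}, such as cancellation in the remainders for moduli larger than $x$.

\subsection{Structure of the paper}
In Section~\ref{sec:reform} we attach to an integer one of $O(\log k)$ types, describing its smallest prime factors. Tests then become polynomials in the numbers of entries of each type. In Section~\ref{sec:quadratic} we bound a quadratic form, and so the number of entries free of small prime factors, when the weight is a square.

Section~\ref{sec:signed} contains the main step. The square of a multinomial probability for $k$ trials is essentially a multinomial probability for $2k$ trials. This turns an $L^1$ question for a polynomial of arbitrary sign into the $L^2$ question already treated, without loss in the constant. It is a discrete, many-variable relative of the principle of Mhaskar and Saff \cite{MS} that a weighted polynomial lives on the same set in every $L^p$ norm.

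In Section~\ref{sec:primes} we pass from integers without small prime factors to primes. Section~\ref{sec:solve} joins the pieces into one weight for arbitrarily large $K$.

\section{Reformulations}\label{sec:reform}

\subsection{Parameters}
Fix $0<\ve\le1/100$. The constant in $O(\ve)$, and $c_0,c_1,\dots$, are absolute. All other implied constants may depend on $\ve$, but on nothing else. We assume that $k$ is large in terms of $\ve$, that $x$ is large in terms of $\ve$ and $k$, and that $r\le\ve^2\log k$.

Choose integers $B$ and $L$ with $\log B\ge1/\ve$ and $\beta:=B^{1/L}\le1+\ve$, and put $\lambda:=\log\beta$. Let $\varpi$ be the law of a vector $z=(z_1,\dots,z_L)$ of independent Poisson variables of mean $\lambda$; thus $\varpi(0)=1/B$. In defining the \emph{weighted degree} of a polynomial we give $z_l$ the weight $\beta^{l-1}$. Polynomials $F$ of weighted degree at most $B$ form a finite-dimensional space. So we can fix an integer $C\ge1$ such that all of them satisfy
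\begin{equation}\label{box}
\sum_{z\in\{0,\dots,C\}^L}\varpi(z)F(z)^2\ge(1-\ve)\sum_z\varpi(z)F(z)^2 .
\end{equation}
Put $t_j:=B^j/k$, let $J$ be the largest index with $t_J\le(\log k)^{-4}$, and set
\[
\eta:=t_J,\qquad \Lambda:=e^{-\gamma}\eta^{-1}\log k,
\]
where $\gamma$ is Euler's constant. Thus $\Lambda\asymp\log^5k$.

Let $\R(t)$ be the set of $n\in\X$ having no prime factor $\le x^t$. We use the following standard facts on Buchstab's function $\omega$, see \cite[Ch.~III.6]{T}. If $u=\log y/\log y'$ stays in a compact subset of $[2,\infty)$, the number of integers in $(y,2y]$ with no prime factor $\le y'$ is asymptotic to $\omega(u)y/\log y'$. We have $1/2\le\omega\le1$, and $u\omega(u)=1+\log(u-1)$ on $[2,3]$. The difference $\omega(u)-e^{-\gamma}$ decays at least exponentially. Finally, the formula for the Laplace transform of $\omega$ is equivalent to
\begin{equation}\label{buch}
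\sum_{m\ge1}\frac1{m!}\int_{\substack{s_1,\dots,s_m\ge1\\ s_1+\dots+s_m\le v}}\frac{ds_1\cdots ds_m}{s_1\cdots s_m}=\int_1^v\omega(u)\,du .
\end{equation}

\subsection{A law with finitely many types}
We isolate a part of the uniform measure on $\X$ which has an exact product structure and includes all the primes.

For $1\le j\le J$ and $1\le l\le L$, the \emph{cell} $(j,l)$ consists of the primes $p$ with $\beta^{l-1}t_{j-1}<\log p/\log x\le\beta^lt_{j-1}$. Let $C':=\lfloor\log k\rfloor$ and $Z:=\sum_{i=0}^{C'}\lambda^i/i!$. In every cell choose $z_{j,l}\in\{0,\dots,C'\}$, taking the value $i$ with probability $\lambda^i/(i!Z)$. Choose also an ordered $C'$-tuple of distinct primes of the cell, with probability proportional to the reciprocal of their product. All these choices are independent. Keep the first $z_{j,l}$ primes of each tuple, and let $a$ be the product of all the primes kept. Then $a\le x^{2\eta LC'}\le x^{1/2}$.

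If $a>1$, put $n=an'$, with $n'$ uniform among the integers in $(x/a,2x/a]$ having no prime factor $\le x^\eta$. If $a=1$, choose $n\in\R(\eta)$ as follows. Every element of
\[
\CC:=\R(1/2-\ve)
\]
gets probability $(1+\ve)/|\R(\eta)|$, and the remaining mass is spread evenly over $\R(\eta)\setminus\CC$. Since
\begin{equation}\label{ratio}
|\CC|/|\R(\eta)|=(1+O(\ve))e^\gamma\eta,
\end{equation}
each of these other elements gets between $(1-\ve)/|\R(\eta)|$ and $1/|\R(\eta)|$. Let $\nu$ be the law of $n$.

The \emph{type} of $n$ is $*$ if $a=1$. Otherwise let $j$ be the first index for which $z=(z_{j,1},\dots,z_{j,L})\ne0$. The type is $(j,z)$ if $z\in\{0,\dots,C\}^L$, and $(j,\infty)$ if not. We write $j(y)$ for the first component of a type $y$, and put $j(*):=J$. Let $\T$ be the set of types, $\pi$ the law of the type, and $\T_j:=\{y:j(y)\ge j\}$. Then $|\T|\ll\log k$. As $Z=e^\lambda(1+O(k^{-2}))$, we have
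\begin{equation}\label{pi}
\pi(j,\tau)=(1+O(1/k))B^{1-j}\varpi(\tau),\qquad \pi(\T_j)=(1+O(1/k))B^{1-j},
\end{equation}
where $\varpi(\infty)$ is the mass outside the box. Similarly $\pi(*)=(1+O(1/k))/(k\eta)$.

\begin{lemma}\label{l:reduce}
Let $K'\ge K$. Suppose that $\Q$ is a probability measure on $\X^{K'}$ supported on $m$-sparse tuples, that $\Q\le\Omega\,\nu^{\otimes K'}$ for some number $\Omega$, and that $\Q$ and $\nu^{\otimes K'}$ give the same mean to every simple test. Then there is an invisible weight $w\le\Omega$ on $\X^K$ supported on $m$-sparse tuples.
\end{lemma}
\begin{proof}
As $x\to\infty$, the sum of $1/p$ over a cell tends to $\lambda$. Hence every possible value of $a$ has probability $(1+o(1))\pi(*)/a$, uniformly. The number of choices for $n'$ is at least $(1-\ve/2)|\R(\eta)|/a$, because $\omega(u)$ is close to $e^{-\gamma}$ for $u\ge1/(2\eta)$. Therefore $\nu(n)\le(1+\ve)\pi(*)/|\R(\eta)|$ for all $n$, with equality on $\CC$. In particular $\nu$ attains its maximum at every prime of $\X$.

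Now choose $\bn$ uniformly, and mark each entry independently with probability $\nu(n_i)/\max\nu$. Unmarked entries are composite. Given the set of marked indices and the unmarked values, the marked entries are independent with law $\nu$. Replace them by the corresponding entries of an independent sample from $\Q$. Since $b(n)=1$ on the support of $\nu$, under this conditioning any test is a constant multiple of a simple test in the marked entries, so its mean is unchanged. The new tuple is $m$-sparse, and its density $w$ with respect to the uniform measure is at most $\Omega$.
\end{proof}

\subsection{The choice of the function spaces}
For $u\ge0$ we define a space $W_u$ of real functions on $\T$. For $u<t_0$ it consists of the constants, and for $u\ge\eta$ of all functions. For $t_{j-1}\le u<t_j$ it consists of those $f$ for which there is a polynomial $F$ of weighted degree at most $u/t_{j-1}$ such that
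\[
f(j,z)=F(z)\quad(z\ne\infty),\qquad f(*)=f(j',\tau)=F(0)\quad(j'>j).
\]
The values at $(j,\infty)$ and outside $\T_j$ are unrestricted.

\begin{lemma}\label{l:W}
The spaces $W_u$ increase with $u$, and $W_uW_{u'}\subset W_{u+u'}$. If $u<t_{j-1}$, the members of $W_u$ are constant on $\T_j$. For $d=x^u$ the function $y\mapsto\nu(d\text{ divides }n\mid y)$ belongs to $W_u$.
\end{lemma}
\begin{proof}
Monotonicity and the second assertion follow from the definition. For the product it suffices to treat $u'\le u$ and $t_{j-1}\le u<t_j$. If $u+u'<t_j$, we multiply the two polynomials. Otherwise we note that the product takes the same value at $*$ and at all $(j',\tau)$ with $j'>j$, so it lies in $W_{t_j}$.

The last assertion is trivial for $u<t_0$ and for $u\ge\eta$. Let $t_{j-1}\le u<t_j$. The function vanishes on $\T_j$ unless $d$ is squarefree and composed of primes from the cells $(j,l)$. Suppose it has $e_l$ primes in the cell $(j,l)$. The tuples of primes are exchangeable, so given $(z_{j,1},\dots,z_{j,L})=z$ the probability that $d\mid n$ is a constant multiple of $\prod_l\binom{z_l}{e_l}$. This has weighted degree $\sum_le_l\beta^{l-1}\le u/t_{j-1}$.
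\end{proof}

Let $V_s$ be the span of the products $\prod_if_i(y_i)$ with $f_i\in W_{u_i}$ and $\sum u_i\le s$; the number of variables will be clear from the context. For a tuple $\by$ of types let $N_y$ be the number of its entries equal to $y$, and let $\bN=(N_y)_{y\in\T}$ be its \emph{count vector}. Put $X_f:=\sum_yf(y)N_y$. Let $\A_s$ be the space of polynomials in $\bN$ spanned by the finite products $\prod_iX_{f_i}$ with $f_i\in W_{u_i}$ and $\sum u_i\le s$. Write $D_j:=\lceil2/t_{j-1}\rceil$, and let $\mathbf e_y$ be the unit vectors.

\begin{lemma}\label{l:A}
Let $s\le2$.
\begin{enumerate}
\item[(a)] The symmetrization of a member of $V_s$ is given by a polynomial in $\A_s$. Conversely, a member of $\A_s$, regarded as a function of $\by$, lies in $V_s$.
\item[(b)] $\A_s$ is invariant under the substitutions $\bN\mapsto\bN'+\bN/2$.
\item[(c)] For $y,y'\in\T_j$, a member of $\A_s$ has degree at most $D_j$ on each line of direction $\mathbf e_y-\mathbf e_{y'}$.
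\end{enumerate}
\end{lemma}
\begin{proof}
The symmetrization of $\prod f_i(y_i)$ is a multiple of the sum of $\prod f_i(y_{\iota_i})$ over distinct indices $\iota_i$. By inclusion--exclusion over the coincidences among the indices, it is a combination of products $\prod_UX_{f_U}$. Here $U$ runs over the parts of a partition and $f_U=\prod_{i\in U}f_i$, so Lemma~\ref{l:W} applies. The converse follows on multiplying out $\prod X_{f_i}$ and using the same lemma. For (b), the substitution sends $X_f$ to a constant plus $X_f/2$. For (c), only factors with $u_i\ge t_{j-1}$ vary along the line.
\end{proof}

\section{An estimation of the quadratic form}\label{sec:quadratic}

\subsection{One entry}
\begin{lemma}\label{l:one}
There is a function $\mathcal K$ on $[t_0,\infty)$ such that
\[
\pi(*)f(*)^2\le\mathcal K(u)\sum_{y\in\T_j}\pi(y)f(y)^2\qquad(f\in W_u,\ u\ge t_{j-1},\ 1\le j\le J),
\]
and $\int_{t_0}^\infty\mathcal K(u)u^{-2}\,du\le(1+O(\ve))\Lambda$.
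\end{lemma}
\begin{proof}
For $u\ge\eta$ take $\mathcal K(u)=1$. Otherwise we may assume $t_{j-1}\le u<t_j$, since the sets $\T_j$ decrease. Put $v=u/t_{j-1}$ and let $F$ be the polynomial belonging to $f$. By \eqref{box} and \eqref{pi},
\[
\sum_{y\in\T_j}\pi(y)f(y)^2\ge(1-2\ve)B^{1-j}\sum_z\varpi(z)F(z)^2 .
\]
The orthonormal Charlier polynomial of degree $e$ for the Poisson law of mean $\lambda$ has square $\lambda^e/e!$ at $0$. Expanding $F$ in products of these and using the Cauchy--Schwarz inequality, we get
\[
F(0)^2\le\Big(\sum_{\sum e_l\beta^{l-1}\le v}\ \prod_l\frac{\lambda^{e_l}}{e_l!}\Big)\sum_z\varpi(z)F(z)^2 .
\]
With $m=\sum e_l$, the product in the bracket equals $\frac1{m!}\int\prod ds_i/s_i$, taken over the $m$-tuples having $e_l$ coordinates in $(\beta^{l-1},\beta^l]$ for each $l$. Such tuples have $\sum s_i\le\beta v$. By \eqref{buch} the bracket is at most $1+\int_1^{\beta v}\omega\le e^{-\gamma}\beta v+c_0$. So we may take
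\[
\mathcal K(u)=(1+O(\ve))\,\eta^{-1}\big(e^{-\gamma}u+c_0t_{j-1}\big).
\]
The integral is then at most $(1+O(\ve))\eta^{-1}J(e^{-\gamma}\log B+c_0)+\eta^{-1}$. It remains to use $J\log B\le\log k$ and $J\le\ve\log k$.
\end{proof}

\subsection{Many entries}
The weighted Cauchy--Schwarz inequality in the next proof is modelled on the upper bound for $M_k$ in \cite{P}.

\begin{proposition}\label{p:L2}
Let $\ve\le s\le2$, $1\le j\le J$ and $1\le k'\ll1/t_{j-1}$. Let $\tilde\pi$ be a probability measure on $\T_j$ proportional to $\kappa_y\pi(y)$, where $1-\ve\le\kappa_y\le1$, and let $\tilde\E$ denote the mean for $\tilde\pi^{\otimes k'}$. Then for all $G\in V_s$
\[
\tilde\E\big(G^2(1+\ve)^{N_*}\big)\le e^{\ve\xi}\,\tilde\E G^2,\qquad \xi=(1+O(\ve))s\Lambda .
\]
\end{proposition}
\begin{proof}
The restrictions of the $W_u$ to $\T_j$ form a finite chain, right-continuous in $u$. Choose an orthonormal basis $(e_\alpha)$ of $L^2(\tilde\pi)$ and numbers $u_\alpha$ such that the $e_\alpha$ with $u_\alpha\le u$ span the restriction of $W_u$. Here $e_0=1$, $u_0=0$, and $u_\alpha\ge t_{j-1}$ for $\alpha\ne0$. Lemma~\ref{l:one}, applied to $\sum_{u_\alpha\le u}e_\alpha(*)e_\alpha$, gives $\tilde\pi(*)\sum_{u_\alpha\le u}e_\alpha(*)^2\le\mathcal K(u)/(1-\ve)$ for $u\ge t_{j-1}$. Integrating against $u^{-2}du$, we find
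\begin{equation}\label{resolvent}
\tilde\pi(*)\sum_{\alpha\ne0}\frac{e_\alpha(*)^2}{u_\alpha}\le(1+O(\ve))\Lambda .
\end{equation}
Write $G=\sum G_{\boldsymbol\alpha}\prod_ie_{\alpha_i}(y_i)$. Only indices with $\sum_iu_{\alpha_i}\le s$ occur. Put $\varsigma:=\ve s/k'$. For each $i$,
\begin{align*}
\tilde\E(G^2\one_{y_i=*})&=\tilde\pi(*)\sum_{(\alpha_l)_{l\ne i}}\Big(\sum_{\alpha_i}G_{\boldsymbol\alpha}e_{\alpha_i}(*)\Big)^2\\
&\le\tilde\pi(*)\sum_\alpha\frac{e_\alpha(*)^2}{u_\alpha+\varsigma}\ \sum_{\boldsymbol\alpha}G_{\boldsymbol\alpha}^2(u_{\alpha_i}+\varsigma).
\end{align*}
We sum over $i$ and use $\sum_i(u_{\alpha_i}+\varsigma)\le(1+\ve)s$. The term $\alpha=0$ contributes $O(k'\tilde\pi(*))\tilde\E G^2$, and $k'\tilde\pi(*)\ll1/\eta$ by \eqref{pi}. This is negligible compared with $\ve s\Lambda$. Hence \eqref{resolvent} gives $\tilde\E(G^2N_*)\le\xi\,\tilde\E G^2$.

The same bound holds with fewer variables, and setting some variables equal to $*$ leaves a member of $V_s$. By induction on $l$,
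\[
\tilde\E\big(G^2N_*(N_*-1)\cdots(N_*-l+1)\big)\le\xi^l\,\tilde\E G^2 .
\]
Multiply by $\ve^l/l!$ and sum over $l\ge0$.
\end{proof}

\section{Weights of arbitrary sign}\label{sec:signed}

For real vectors $\bN\ge0$ with $\sum_yN_y=k$ put
\[
P(\bN):=k!\prod_{y\in\T}\frac{\pi(y)^{N_y}}{\Gamma(N_y+1)} .
\]
We call the integer vectors among them \emph{lattice points}. There are $e^{O(\log^2k)}$ of these, and on them $P$ is the law of the count vector under $\pi^{\otimes k}$. In the next two subsections $\ve\le s\le2$, and $g\in\A_s$ is normalized so that the maximum of $|g|P$ over the lattice points is $1$. A lattice point is \emph{heavy} if $|g|P>e^{-\log^3k}$ there.

\subsection{Two interpolation lemmas}
\begin{lemma}\label{l:crude}
If $\bN$ is heavy and $y,y'\in\T_j$, then
\[
N_{y'}\le16\,\frac{\pi(y')}{\pi(y)}\,(N_y+3D_j)+3D_j .
\]
\end{lemma}
\begin{proof}
Suppose not. Write $D=D_j$ and $F(i)=g(\bN+i\mathbf e_y-i\mathbf e_{y'})$. For $1\le i\le2D+1$, the step from $i-1$ to $i$ multiplies $P$ by
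\[
\frac{\pi(y)(N_{y'}-i+1)}{\pi(y')(N_y+i)}\ge16 .
\]
So $|F(i)|P(\bN)\le16^{-D}$ for $D+1\le i\le2D+1$. Since $\deg F\le D$, we can recover $F(0)$ by Lagrange interpolation at these nodes. The absolute values of the coefficients have sum at most $\binom{2D+1}D2^D\le8^D$. Thus $|g(\bN)|P(\bN)\le2^{-D}$, which is impossible because $D\ge\log^4k$.
\end{proof}

\begin{lemma}\label{l:half}
Let $D\ge1$ be an integer, $a,b\ge10D$, $\alpha>0$, and
\[
v(u):=\frac{\alpha^u}{\Gamma(a+u+1)\Gamma(b-u+1)} .
\]
Every polynomial $F$ of degree at most $D$ satisfies
\[
|F(0)|v(0)\le3(D+1)^2\sqrt{\alpha(b+1)}\ \max_{u\in\frac12+\mathbb Z,\ |u|\le D+1}|F(u)|v(u).
\]
\end{lemma}
\begin{proof}
Put $\sigma:=\exp((\log v)'(0))$, so that $\sigma\le\alpha(b+1)$. From $(\log\Gamma)''(t+1)\le1/t$ we get $(\log v)''\ge-1/(4D)$ on $[-2D,2D]$. Therefore $v(u)\ge v(0)\sigma^ue^{-u^2/(8D)}$ on this interval.

Let $i_0$ maximize $\binom Di\sigma^{-i}$ for $0\le i\le D$. The second differences of $\log\binom Di$ are at most $-\frac1{i+1}-\frac1{D-i+1}\le-\frac1D$. With $h=|i-i_0|$ this gives
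\[
\binom Di\le\binom D{i_0}\sigma^{i-i_0}e^{-h(h-1)/(2D)} .
\]
Interpolate at the nodes $u_i=i-i_0-\frac12$, $0\le i\le D$. As $\prod_l|u_l|\le(i_0+1)!\,(D-i_0)!$, the coefficient $L_i$ of $F(u_i)$ in the formula for $F(0)$ satisfies
\[
|L_i|=\frac{\prod_{l\ne i}|u_l|}{i!\,(D-i)!}\le2(D+1)\binom Di\Big/\binom D{i_0}.
\]
Consequently
\[
|L_i|\frac{v(0)}{v(u_i)}\le2(D+1)\sqrt\sigma\,\exp\Big(\frac{(h+\frac12)^2}{8D}-\frac{h(h-1)}{2D}\Big)\le3(D+1)\sqrt\sigma,
\]
and we sum over $i$.
\end{proof}

\subsection{Doubling the number of entries}
\begin{proposition}\label{p:L1}
Every heavy point has $N_*\le s\Lambda_1$, where $\Lambda_1:=\frac12(1+c_1\ve)\Lambda$.
\end{proposition}
\begin{proof}
Let $\bN^0$ be heavy. Put $R_y:=20BD_{j(y)}$, and call $y$ \emph{scarce} if $N^0_y<R_y/\ve$. The types with $j(y)=1$ are scarce, since $D_1=2k$. Let $j_0$ be the largest value of $j(y)$ for a scarce $y$.

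By \eqref{pi}, types with the same $j(y)$ have comparable probabilities. So Lemma~\ref{l:crude} gives $N^0_y\ll D_{j_0}$ whenever $j(y)=j_0$. If $j_0=J$, then $N^0_*\ll1/\eta$ and we are done. Assume $j_0<J$ and put $\T':=\T_{j_0+1}$. The same lemma gives
\[
N^0_{(j+1,\tau)}\le\tfrac12N^0_{(j,\tau)}+5D_j,\qquad N^0_*\ll N^0_{(J,\infty)}+D_J .
\]
Since the $D_j$ decrease geometrically, it follows that
\begin{equation}\label{few}
\sum_{y\in\T'}N^0_y\ll D_{j_0}\ll1/t_{j_0}.
\end{equation}

We now freeze the coordinates outside $\T'$, set aside $R_y$ entries of each type $y\in\T'$, and double the rest. Put $M^0_y:=2(N^0_y-R_y)$ for $y\in\T'$, and $k':=\sum M^0_y$. Let $\bM$ run over the nonnegative integer vectors indexed by $\T'$ with sum $k'$. Define $\bN=\bN(\bM)$ by
\[
N_y=R_y+M_y/2\quad(y\in\T'),\qquad N_y=N^0_y\quad(y\notin\T').
\]
Then $\sum N_y=k$ and $\bN(\bM^0)=\bN^0$. By Lemma~\ref{l:A}, $G(\bM):=g(\bN(\bM))$ defines a member of $V_s$ on $(\T')^{k'}$.

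We claim that for every $\bM$
\begin{equation}\label{offlattice}
|G(\bM)|\,P(\bN(\bM))\le e^{O(\log^2k)} .
\end{equation}
List $\T'$ as $y_1,y_2,\dots$ with $j(y_i)$ nonincreasing, so that successive values of $j(y_i)$ differ by at most $1$. Go through the list up to its last but one member. If the coordinate $y_i$ is not an integer, move the point in the direction $\mathbf e_{y_i}-\mathbf e_{y_{i+1}}$ according to Lemma~\ref{l:half}, with
\[
D=D_{j(y_{i+1})}\le BD_{j(y_i)},\qquad \alpha=\pi(y_i)/\pi(y_{i+1})\ll1 .
\]
So far the coordinate $y_{i+1}$ is untouched, and the coordinate $y_i$ has changed by at most $D_{j(y_i)}+1$. Hence both are at least $10D$, as required. The move makes the coordinate $y_i$ an integer and decreases $|g|P$ at most by a factor $k^{O(1)}$. The last coordinate is then an integer too, because the sum is $k$. We reach a lattice point in $O(\log k)$ moves, which proves \eqref{offlattice}.

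No type in $\T'$ is scarce, so $\kappa_y:=1-R_y/N^0_y$ lies in $[1-\ve,1]$. Let $\tilde\pi$ be the probability measure on $\T'$ proportional to $\kappa_y\pi(y)$, and let $\tilde P(\bM)$ be the multinomial law for $k'$ trials. The duplication formula gives $M!\asymp2^M\Gamma(M/2+1)^2/\sqrt{M+1}$. Hence, with a number $\Delta>0$ independent of $\bM$,
\[
\tilde P(\bM)=\Delta\,e^{O(\log^2k)}P(\bN)^2\prod_{y\in\T'}\psi_y(N_y)^2,\qquad
\psi_y(N):=\frac{\kappa_y^N\,\Gamma(N+1)}{\Gamma(N-R_y+1)} .
\]
The ratio $\psi_y(N+1)/\psi_y(N)=\kappa_y(N+1)/(N+1-R_y)$ is at least $1$ exactly when $N+1\le N^0_y$. So on the integers $N\ge R_y$ the maximum of $\psi_y$ is at $N^0_y$. At half-integers $\psi_y(N)\le\kappa_y^{-1/2}\psi_y(N+\frac12)\le2\psi_y(N_y^0)$. Using \eqref{offlattice} and the fact that $\bN^0$ is heavy, we obtain
\[
G(\bM)^2\tilde P(\bM)\le e^{O(\log^3k)}G(\bM^0)^2\tilde P(\bM^0).
\]
There are $e^{O(\log^2k)}$ vectors $\bM$, so the same bound holds for $\tilde\E G^2$.

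By \eqref{few}, Proposition~\ref{p:L2} applies with $j=j_0+1$. Keeping only the term $\bM^0$ on its left-hand side, we get
\[
(1+\ve)^{M^0_*}\le\exp\big(\ve\xi+O(\log^3k)\big).
\]
As $\Lambda\asymp\log^5k$, this yields $2(1-\ve)N^0_*\le M^0_*\le(1+O(\ve))s\Lambda$.
\end{proof}

\subsection{Existence of dual functions}
\begin{lemma}\label{l:dual}
Let $V$ be a linear space of functions on a finite probability space, and $\mathcal B$ an event with $\E(|g|\one_{\mathcal B})\le\delta\,\E(|g|\one_{\mathcal B^c})$ for all $g\in V$. Then some function orthogonal to $V$ equals $1$ on $\mathcal B$ and has absolute value at most $\delta$ outside $\mathcal B$.
\end{lemma}
\begin{proof}
The functional $g|_{\mathcal B^c}\mapsto-\E(g\one_{\mathcal B})$ is well defined and has norm at most $\delta$ on a subspace of $L^1(\mathcal B^c)$. By the Hahn--Banach theorem it is represented by a function bounded by $\delta$. Extend this function by $1$ on $\mathcal B$.
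\end{proof}

From now on $\delta:=e^{-\log^2k}$.

\begin{corollary}\label{c:dual}
For $\ve\le s\le2$ there is a function $\phi_s$ on $\T^k$, orthogonal to $V_s$ with respect to $\pi^{\otimes k}$, such that $\phi_s=1$ where $N_*>s\Lambda_1$ and $|\phi_s|\le\delta$ elsewhere.
\end{corollary}
\begin{proof}
Let $\mathcal B$ be the set of lattice points with $N_*>s\Lambda_1$. For normalized $g\in\A_s$, Proposition~\ref{p:L1} shows that the sum of $|g|P$ over $\mathcal B$ is at most $e^{O(\log^2k)-\log^3k}\le\delta$, while the sum over the complement is at least $1$. Lemma~\ref{l:dual} gives a function of the count vector orthogonal to $\A_s$. By Lemma~\ref{l:A}(a) it is orthogonal to $V_s$.
\end{proof}

\section{From integers without small prime factors to primes}\label{sec:primes}

Only $O(\log\log k)$ scales remain between $x^\eta$ and $x^{1/2}$, and on these a cruder tool suffices. Results like the next lemma are well known \cite{Ba,BHLV}; for the combination of duality and hypercontractivity see \cite{AH}.

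\begin{lemma}\label{l:wise}
Let $m\ge0$ and $E\ge1$ be integers and $1/40\le\rho\le2/3$. There are $m$ Bernoulli variables of mean $\rho$, any $E$ or fewer of which are independent, whose sum never exceeds $\rho m+c_2\sqrt{mE}$.
\end{lemma}
\begin{proof}
Start with independent variables, and let $V$ be the space of polynomials of degree at most $E$ in them. Hypercontractivity gives $\|g\|_2\le c_3^E\|g\|_1$ for $g\in V$ \cite[\S10.3]{O}. By Hoeffding's inequality, the event $\mathcal B$ that the sum exceeds the stated bound has probability at most $e^{-2c_2^2E}$. For large $c_2$ the Cauchy--Schwarz inequality gives $\E(|g|\one_{\mathcal B})\le\frac12\|g\|_1$. So Lemma~\ref{l:dual} applies with $1$ in place of $\delta$. If $\phi$ is the resulting function, $1-\phi$ is the density of the required law.
\end{proof}

Let $\nu^+_y$ be $\nu$ conditioned on the type $y$. Put $\nu^-_y:=\nu^+_y$ for $y\ne*$, and obtain $\nu^-_*$ from $\nu^+_*$ by spreading the mass of $\CC$ evenly over the composite elements of $\CC$. These make up a proportion at least $\ve$ of $\CC$, since $|\CC|\sim(1+\log\frac{1+2\ve}{1-2\ve})x/\log x$.

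\begin{proposition}\label{p:top}
For each $\by\in\T^k$ there are probability measures $\Q^+_\by$ and $\Q^-_\by$ on $\X^k$ with the following properties.
\begin{enumerate}
\item[(a)] A simple test $\prod f_i(n_i)$ has mean $\prod_i\nu^\pm_{y_i}(f_i)$ under $\Q^\pm_\by$.
\item[(b)] Under $\Q^-_\by$ no entry is prime. Under $\Q^+_\by$ the number of primes is at most $(1+O(\ve))e^\gamma\eta N_*+O(\ve)\log k$.
\item[(c)] $\Q^\pm_\by\le O(1/\eta)^k\bigotimes_i\nu^+_{y_i}$. If $N_*\le2\Lambda_1$, then $\Q^-_\by\le k^{O(1)}\Q^+_\by$.
\end{enumerate}
\end{proposition}
\begin{proof}
Take a geometric progression $\eta=\eta_0<\dots<\eta_Q=1/2-\ve$ with ratio in $[4,16]$; then $Q\ll\log\log k$. Put
\[
\CC_q:=\R(\eta_q),\qquad\rho_q:=\nu(\CC_q)/\nu(\CC_{q-1}),\qquad\sigma_q:=\nu(\CC)/\nu(\CC_q).
\]
On $\CC_0$ the measure $\nu$ is constant up to factors $1\pm\ve$. Together with $1/2\le\omega\le1$ this gives $1/40\le\rho_q\le2/3$ and $\sigma_q\le3\eta_q$.

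Let $S_0:=\{i:y_i=*\}$. For $q=1,\dots,Q$ choose $S_q\subset S_{q-1}$ by Lemma~\ref{l:wise}, with $\rho=\rho_q$ and $E=E_q:=r+\lceil1/\eta_{q-1}\rceil$. Given these sets, choose the $n_i$ independently. For $i\notin S_0$ use $\nu^+_{y_i}$. For $i\in S_{q-1}\setminus S_q$ use $\nu$ conditioned on $\CC_{q-1}\setminus\CC_q$. For $i\in S_Q$ use $\nu^\pm_*$ conditioned on $\CC$. This defines $\Q^\pm_\by$.

If all the choices of subsets used fully independent variables, the law would be $\bigotimes\nu^\pm_{y_i}$. We make this replacement for $q=Q,Q-1,\dots,1$ in turn. Suppose it has been made in the steps after the $q$-th. If $i\notin I$ and $d_i\le x^{\eta_{q-1}}$, then $f_i$ is constant on $\CC_{q-1}$. By \eqref{levels} there are at most $E_q$ other indices. The conditional mean of the test, given $S_0,\dots,S_q$, therefore involves at most $E_q$ of the variables of step $q$. So this step can be replaced as well, and (a) follows.

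Put $A_q:=\sigma_q|S_q|$. Since $\sigma_q\rho_q=\sigma_{q-1}$, we have
\[
A_q\le A_{q-1}+c_2\sqrt{40\sigma_qE_qA_{q-1}},\quad\text{whence}\quad
\sqrt{A_q}\le\sqrt{A_{q-1}}+c_4(1+\sqrt{r\eta_q}).
\]
Summing, and recalling that $r\le\ve^2\log k$, we get $\sqrt{|S_Q|}\le\sqrt{\sigma_0N_*}+O(\ve)\sqrt{\log k}$. Thus
\[
|S_Q|\le(1+\ve)\sigma_0N_*+O(\ve)\log k .
\]
All the primes have their indices in $S_Q$, and $\sigma_0=(1+O(\ve))e^\gamma\eta$ by \eqref{ratio}. This gives (b).

Each set on which $\nu^+_*$ was conditioned has $\nu_*^+$-measure $\gg\eta$, which gives the first part of (c). Given the sets $S_q$, the law with sign $-$ is at most $\ve^{-|S_Q|}$ times the law with sign $+$. If $N_*\le2\Lambda_1$, then $|S_Q|\ll\log k$, and the second part follows.
\end{proof}

\section{Solving the extremal problem}\label{sec:solve}

\subsection{Setting up the measure}
For $K=k$ it would be enough to mix $\Q^+_\by$ and $\Q^-_\by$ with coefficients $1-\phi_s$ and $\phi_s$, where $s=\theta+2\ve$. For longer tuples we must also control windows which meet two groups of $k$ entries. We do this with a telescoping sum of the kind used by Smolyak \cite{Sm} for cubature.

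Let $K'=Ak$, where $A=\lceil K/k\rceil+1$. Split $\by\in\T^{K'}$ into consecutive groups $\by^1,\dots,\by^A$ of length $k$, and split $\bn$ likewise. Put $\ell^*:=\lceil\theta/\ve\rceil+2$, so that $\theta+2\ve\le\ell^*\ve\le\theta+3\ve$. Define functions on $\T^k$ by
\[
\chi_0:=1-\phi_\ve,\qquad\chi_\ell:=\phi_{\ell\ve}-\phi_{(\ell+1)\ve}\quad(1\le\ell<\ell^*),\qquad\chi_{\ell^*}:=\phi_{\ell^*\ve}.
\]
Their sum is $1$, and $\chi_\ell$ is orthogonal to $V_{\ell\ve}$ for $\ell\ge1$.

Let $\ell^0_a$ be the largest $\ell\in\{1,\dots,\ell^*\}$ with $N_*(\by^a)>\ell\ve\Lambda_1$, or $0$ if there is none. By Corollary~\ref{c:dual}, at the point $\by^a$ we have
\begin{equation}\label{chi}
\chi_\ell=0\ \ (\ell<\ell^0_a),\qquad|\chi_{\ell^0_a}-1|\le\delta,\qquad|\chi_\ell|\le2\delta\ \ (\ell>\ell^0_a).
\end{equation}
For $\bl\in\{0,\dots,\ell^*\}^A$ put $\ell_0=\ell_{A+1}=0$, and call the group $a$ \emph{closed} if $\ell_a+\max(\ell_{a-1},\ell_{a+1})\ge\ell^*$. Otherwise call it \emph{open}. Let $\iota(a,\bl)$ be the sign $-$ for closed groups and $+$ for open ones. We define
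\begin{equation}\label{Qdef}
\Q(\bn):=\sum_\by\pi^{\otimes K'}(\by)\sum_{\bl}\ \prod_{a=1}^A\chi_{\ell_a}(\by^a)\,\Q^{\iota(a,\bl)}_{\by^a}(\bn^a).
\end{equation}

\begin{lemma}\label{l:means}
The signed measure $\Q$ gives every simple test the same mean as $\nu^{\otimes K'}$. In particular its total mass is $1$.
\end{lemma}
\begin{proof}
If every sign in \eqref{Qdef} were $+$, this would follow from $\sum\chi_\ell=1$ and Proposition~\ref{p:top}(a). So it suffices to show, for each $\bl$, that its contribution to the mean is unchanged when all signs are replaced by $+$.

This is clear if no group is closed. It is also clear if $I=\emptyset$ and all $d_i\le x^{1/2-\ve}$, because then every $f_i$ is constant on $\CC$, and $\nu^+_y(f_i)=\nu^-_y(f_i)$.

In the remaining cases put $u_i:=\eta$ for $i\in I$ and $u_i:=\min(\eta,\log d_i/\log x)$ for $i\notin I$. By Lemma~\ref{l:W}, both functions $y\mapsto\nu^\pm_y(f_i)$ lie in $W_{u_i}$; note that they coincide when $u_i<\eta$. Under (II) we have $\sum u_i\le\theta+r\eta$. Under (I) some $d_i$ exceeds $x^{1/2-\ve}$, so $\sum u_i\le\eta+1/2+\ve$. In either case $\sum u_i\le\theta+2\ve\le\ell^*\ve$.

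Let $s_a$ be the sum of the $u_i$ over the group $a$. Some group is closed, so $\sum_a\ell_a\ge\ell^*$. Hence there is an $a$ with $\ell_a\ge1$ and $s_a\le\ell_a\ve$. By Proposition~\ref{p:top}(a), the contribution of $\bl$ is a product over the groups, and the factor of this group is the inner product of $\chi_{\ell_a}$ with a member of $V_{s_a}$. It vanishes, whichever signs are used.
\end{proof}

\subsection{Positivity}
The functions $\chi_\ell$ may take small negative values. We handle them by an induction familiar from the theory of polymer expansions \cite{D}.

\begin{lemma}\label{l:positive}
For all $\by$ and $\bn$, the sum over $\bl$ in \eqref{Qdef} is nonnegative.
\end{lemma}
\begin{proof}
Denote its terms by $F(\bl)$. By \eqref{chi} only $\bl\ge\bl^0$ contribute, and a group which is closed for $\bl^0$ is closed for all of these. A group which is open for $\bl^0$ has $\ell^0_a<\ell^*$. So it has $N_*\le2\Lambda_1$, and $\Q^-_{\by^a}\le k^{O(1)}\Q^+_{\by^a}$. It follows that if $F(\bl^0)=0$, then all the terms vanish. We may thus assume $F(\bl^0)>0$.

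For $U\subset\{1,\dots,A\}$ let $\Psi(U)$ be the sum of $F(\bl)/F(\bl^0)$ over those $\bl$ which differ from $\bl^0$ exactly on $U$. Such a change closes at most $3|U|$ further groups. Hence
\[
|\Psi(U)|\le\big(4\ell^*\delta\,k^{O(1)}\big)^{|U|}\le100^{-|U|}.
\]
The sign of the group $a$ depends only on $\ell_{a-1},\ell_a,\ell_{a+1}$. So $\Psi(U\cup U')=\Psi(U)\Psi(U')$ whenever $U$ and $U'$ are at distance at least $3$.

Put $Y_a:=\sum_{U\subset\{1,\dots,a\}}\Psi(U)$, with $Y_a=1$ for $a\le0$. We show by induction that $Y_a\ge Y_{a-1}/2>0$. From a set with largest element $a$, split off the maximal chain $U$ descending from $a$ in steps of at most $2$. This gives
\[
Y_a-Y_{a-1}=\sum_U\Psi(U)\,Y_{\min U-3}.
\]
There are at most $2^{l-1}$ such chains with $l$ elements. Each has $\min U-3\ge a-1-2l$, so $0<Y_{\min U-3}\le4^lY_{a-1}$ by the induction hypothesis. Therefore
\[
|Y_a-Y_{a-1}|\le Y_{a-1}\sum_{l\ge1}2^{l-1}4^l100^{-l}\le Y_{a-1}/2 .
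\]
The sum in question is $F(\bl^0)Y_A>0$.
\end{proof}

\subsection{The value of the extremal quantity}
We can now prove \eqref{answer}.

\begin{theorem}\label{t:main}
Let $1/2\le\theta\le1$ and $\ve_0>0$. There are $c>0$ and $k_0$, and for every $k\ge k_0$ numbers $x_0$ and $C_0$, such that the following holds for all $x\ge x_0$, $K\ge k$ and $1\le r\le c\log k$. There is a weight $w:\X^K\to[0,C_0^K]$ such that
\begin{enumerate}
\item[(i)] $\E_0(wT)=\E_0T$ for every test $T$ of the form \eqref{test}, \eqref{levels};
\item[(ii)] if $w(\bn)\ne0$, then any $k$ consecutive entries of $\bn$ contain at most $(\theta/2+\ve_0)\log k$ primes.
\end{enumerate}
No nonnegative weight satisfies {\rm(i)} and {\rm(ii)} with $\theta/2-\ve_0$ in place of $\theta/2+\ve_0$.
\end{theorem}
\begin{proof}
By Lemmas~\ref{l:means} and~\ref{l:positive}, $\Q$ is a probability measure agreeing with $\nu^{\otimes K'}$ on simple tests. By \eqref{chi} and Proposition~\ref{p:top}(c), $\Q\le O(1/\eta)^{K'}\nu^{\otimes K'}$, and $K'\le3K$.

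Consider a nonzero term of \eqref{Qdef}. Any $k$ consecutive entries lie within two adjacent groups $a$ and $a+1$. If both are closed for $\bl^0$, they contain no primes. Otherwise $\ell^0_a+\ell^0_{a+1}\le\ell^*-1$, and so
\[
N_*(\by^a)+N_*(\by^{a+1})\le(\ell^0_a+\ell^0_{a+1}+2)\ve\Lambda_1\le(\theta+4\ve)\Lambda_1 .
\]
Since $e^\gamma\eta\Lambda_1=\frac12(1+c_1\ve)\log k$, Proposition~\ref{p:top}(b) bounds the number of primes in the two groups by $(\theta/2+O(\ve))\log k$. We take $\ve$ small in terms of $\ve_0$, put $c=\ve^2$, and apply Lemma~\ref{l:reduce}. This gives $w$.

The last assertion is Maynard's argument, applied to the first $k$ entries. For smooth $F$ with compact support in $[0,1/2)$ let $\Theta_F(n):=\sum_{d\mid n}\mu(d)F(\log d/\log x)$. By the standard one-dimensional Selberg sieve asymptotic and the prime number theorem, the means of $\Theta_F\Theta_G$ and of $\one_{\text{prime}}\Theta_F\Theta_G$ over $\X$ are
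\[
\frac{\int_0^\infty F'G'+o(1)}{\log x}\qquad\text{and}\qquad\frac{F(0)G(0)+o(1)}{\log x}.
\]
Let $\Theta$ be a linear combination of products $\prod_{i\le k}\Theta_{F_i}(n_i)$ with $\sum_i\max\operatorname{supp}F_i<\theta/2$. By independence, $\E_0(\Theta^2\sum_{i\le k}\one_{n_i\text{ prime}})/\E_0\Theta^2$ tends to the quotient of integrals considered in \cite[\S5]{P}, whose supremum is $\theta M_k/2$. So a certificate \eqref{cert} exists for every $m<\theta M_k/2$ once $x$ is large. Finally, $M_k>\log k-2\log\log k-2$ for large $k$ \cite[Proposition~4.3]{M1}.
\end{proof}

\begin{corollary}\label{c:main}
Under the conditions of Theorem~\ref{t:main}, let $m\ge(\theta/2+\ve_0)\log k$, and let $\Phi\ge0$ be any function of $b(n_1),\dots,b(n_K)$. If a linear combination $T$ of tests is nonpositive on all $m$-sparse tuples with $\Phi>0$, then $\E_0(\Phi T)\le0$.
\end{corollary}
\begin{proof}
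$\Phi T$ is a combination of tests, so $\E_0(\Phi T)=\E_0(w\Phi T)\le0$.
\end{proof}

Let $\Phi$ impose the local conditions of $n+1,\dots,n+K$. The corollary then says that a sieve argument in the sense of \S\ref{sec:conditions} can prove $H_m<k$ only if $k\ge\exp((2/\theta-o(1))m)$. For such arguments the constant $4$ in \eqref{MT} is best possible with the Bombieri--Vinogradov level, and the constant $2$ is best possible on the generalized Elliott--Halberstam conjecture.

\end{document}
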